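# The phase structure of ballistic annihilation in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In ballistic annihilation, particles move at constant velocities and are destroyed in pairs when they touch. On the line, stationary particles placed among symmetric moving ones survive only if their proportion exceeds $1/4$. We show that this phase transition disappears in dimension $d\ge3$. For spheres started from a Poisson process of any intensity, with isotropic nonzero velocities whose speeds are bounded away from zero and infinity, stationary particles survive at every positive proportion $p$. When there is a single nonzero speed we find the critical exponent: in three dimensions the survival probability is of order $p^3$. We also obtain the exact asymptotic density and the survival exponent of an impurity. These results confirm predictions made in 1995 by Krapivsky, Redner, and Leyvraz. No low-density limit is taken.

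## 1. Introduction

*Ballistic annihilation* (BA) is a system of particles that travel at constant, randomly chosen velocities and are removed in pairs on contact. All of its randomness lies in the initial state. The central question is which particles survive.

On the line the answer is dictated by fluctuations. With velocities $\pm1$ in equal proportions, Elskens and Frisch [EF85] found that the density decays like $t^{-1/2}$, although the rate equation gives $1/t$. If a proportion $p$ of the particles is stationary, then these survive exactly when $p>1/4$. This was predicted by Krapivsky, Redner, and Leyvraz [KRL95] and proved by Haslegrave, Sidoravicius, and Tournier [HST21]. Junge and Lyu [JL18] showed that extinction at small $p$ also occurs for asymmetric velocities and weights. These proofs rely on the renewal structure of the line.

The $d$-dimensional version of the problem was posed in [KRL95, Section 3]. There the particles are spheres, and those that move have unit speed and uniformly random directions. If colliding particles are assumed to be uncorrelated, a hypothesis known as *molecular chaos*, then the densities $m$ of moving and $b$ of stationary spheres of diameter $1$ satisfy
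$$b'=-\sigma mb,\qquad m'=-\sigma mb-\sigma\kappa m^2. \tag{1}$$
Here $\sigma$ is the volume of the unit ball of $\mathbb R^{d-1}$, and $\kappa=\mathbb E|U-U'|$ for independent uniform unit vectors $U,U'$. For $d\geq 2$ we have $\kappa>1$, and for $d=3$ we have $\kappa=4/3$. Equations (1) predict that stationary particles always survive, with probability of order $p^{1/(\kappa-1)}$.

Piasecki, Trizac, and Droz [PTD02] argued that, for $d>1$, molecular chaos becomes exact at long times, and simulations support this [Tri02, CDPTW03]. The closest rigorous work is that of Matthies and Theil [MT10], who derived the Boltzmann equation for annihilating spheres in the Boltzmann–Grad limit; see also [LNP19] for a stochastic model. That limit sends the volume fraction to zero and covers a bounded number of mean free times, so it does not decide survival. At a fixed density the first collisions create correlations of order one, and one has to show that the dynamics forgets them.

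We now define the model. Fix $d\ge2$, $\lambda>0$, $a\in(0,1]$, and a rotation invariant probability measure $\nu_1$ on $\{v\in\mathbb R^d: a\le|v|\le1\}$. Particles are balls of diameter $1$ whose centers start at the points of a Poisson process of intensity $\lambda$. Their velocities are independent with law
$$\nu=p\,\delta_0+(1-p)\,\nu_1,\qquad p\in[0,1).$$
Particles that overlap at time $0$ are annihilated at once, in pairs, with the closest pairs first. Afterwards two particles are annihilated when they touch. As in [JL18], stationary particles are called *blockades*. We call the others *movers*, and refer to $a=1$ as the *unit-speed case*.

Let $m(t)$ and $b(t)$ be the densities of movers and blockades at time $t$. Let $S_u(t)$ be the probability that an extra particle with velocity $u$ is still present at time $t$, and set
$$\theta(p)=\lim_{t\to\infty}S_0(t).$$
By ergodicity, the blockades that are never annihilated have density $\lambda p\,\theta(p)$ almost surely.

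### 1.1. Statements of results

Our main result is that the critical proportion of blockades is zero.

**Theorem 1.** *Let $d\ge3$. For every $\lambda>0$ and every $\nu_1$ there is $c>0$ such that*
$$\theta(p)\ge c\,p^{1/(\kappa-1)}\qquad\text{for all }p\in(0,1).$$
*In the unit-speed case there is also $C<\infty$ such that $\theta(p)\le C\,p^{1/(\kappa-1)}$ for all $p\in(0,1)$.*

Thus $\theta(p)\asymp p^3$ for unit speeds in $\mathbb R^3$. The exponent is the one in [KRL95, Eq. (27)]. Our second result gives exact asymptotics when there are no blockades.

**Theorem 2.** *Let $d\ge3$ and $p=0$, and consider the unit-speed case. For every $\lambda>0$,*
$$m(t)=\frac{1+O(t^{-1/60})}{\sigma\kappa\,t}.$$
*Moreover, for each $|u|\le1$ there is $C_u\in(0,\infty)$ such that*
$$S_u(t)\sim C_u\,t^{-\alpha(u)},\qquad \alpha(u)=\mathbb E|U-u|/\kappa .$$

The leading term of $m(t)$ does not depend on $\lambda$. In $\mathbb R^3$ we have $\alpha(u)=(3+|u|^2)/4$. These exponents were predicted in [KRL95, Eqs. (22)–(23)].

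The first step of our argument also works in the plane. It shows that the slow decay seen on the line does not occur in any higher dimension.

**Theorem 3.** *Let $d\ge2$. For all $\lambda$, $\nu_1$, $p$, and $\epsilon>0$, there is $C_\epsilon$ such that $m(t)\le C_\epsilon t^{-1+\epsilon}$ for $t\ge1$.*

We do not prove Theorems 1 and 2 for $d=2$, where our fluctuation bound is exactly borderline. We also do not treat speed distributions that accumulate at zero.

### 1.2. Notation

A *line* is a pair $z=(x_z,v_z)$ with $|v_z|\le1$, and $z(t)=x_z+tv_z$. The initial configuration is a Poisson process $\omega$ of lines with intensity $\Lambda=\lambda\,dx\,\nu(dv)$. The word *particle* is reserved for elements of $\omega$. We write $\varsigma_1$ for the law of $|v|$ under $\nu_1$.

The *contact time* of two lines is
$$T(y,z)=\begin{cases}\inf\{t>0:|y(t)-z(t)|\le1\},&|x_y-x_z|>1,\\ |x_y-x_z|-1,&|x_y-x_z|\le 1.\end{cases}$$
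Pairs are processed in increasing order of $T$, and a pair is annihilated if both members are still present. Negative values of $T$ serve to order the initial overlaps. Finite contact times are almost surely distinct. For an interval $J$, put $N(y,J)=\{z:T(y,z)\in J\}$. Let $N_1(y,J)$ and $N_0(y,J)$ be its moving and stationary parts.

A line $y$ is *free at time $t$* if no particle $z$ with $T(y,z)\le t$ is present just before time $T(y,z)$. Equivalently, $y$ would be present at time $t$ if it were added to $\omega$. Let $\mathcal F_t$ be the set of lines free at time $t$. Then $S_u(t)=\mathbb P((0,u)\in\mathcal F_t)$, and this depends on $u$ only through $|u|$.

We often use the Mecke formula [LP17]: for $g\ge0$,
$$\mathbb E\sum_{z_1,\dots,z_n\in\omega\text{ distinct}}g(z_1,\dots,z_n,\omega)=\int\mathbb E\,g(z_1,\dots,z_n,\omega\cup\{z_1,\dots,z_n\})\,d\Lambda^n .$$
It gives $b(t)=\lambda pS_0(t)$. It also shows that $m(t)$ is the total mass of the measure
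$$f_t(dv)=\lambda(1-p)S_v(t)\,\nu_1(dv).$$

Unless stated otherwise, $p\le3/5$. Constants may depend on $d,\lambda,\nu_1$, but not on $p$. An event has *overwhelming probability* if its complement has probability at most $\exp(-t^c)$ for some $c>0$ and all large $t$. Adapting notation from [EKY13], we write $X\prec A$ if, for each $\epsilon>0$, the bound $X\le t^\epsilon A$ holds with overwhelming probability. For deterministic quantities, $X\lesssim A$ means that $X\le C_\epsilon t^\epsilon A$ for each $\epsilon>0$. All such estimates are uniform in $p$ and in the lines, intervals, and measures involved.

### 1.3. Overview of proofs

The rate at which a particle is destroyed is determined by the measure of the free lines that are about to meet it. Between times $t$ and $2t$, only a bounded number of actual particles travel on such lines. We show that the *measure* of these lines is nevertheless sharply concentrated (Lemma 6). The concentration is strong enough that we may condition on the rare event that the particle has survived. This replaces the hypothesis of molecular chaos.

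Adding one particle changes the system by exactly one particle at all later times. We show that this discrepancy follows a broken line with few segments. Among the free lines aimed at a given particle, each segment obstructs a set of measure about $t^{1-d}$. About $t^d$ initial particles are relevant, so the fluctuations have size about $t^{d/2}t^{1-d}$. This is small precisely when $d>2$.

The count of segments and the bound $t^{1-d}$ both use Theorem 3. That theorem comes from the Cauchy–Schwarz inequality, which forces free lines to cross one another often. Lemma 6 then yields approximate rate equations with summable errors (Lemma 11), and Theorems 1 and 2 follow.

Three of the ingredients are familiar. Following a single discrepancy is standard for annihilating systems; see for instance [CRS18]. The construction by descending chains is as in [DL05]. Counting collisions from both sides is the mass transport principle used in [JL18].

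### 1.4. Organization

Section 2 establishes the basic properties of free lines and proves Theorem 3. Section 3 proves the concentration estimate. Section 4 derives the rate equations and proves Theorems 1 and 2.

## 2. Free lines and proof of Theorem 3

The main tool of this section is the following lemma. It controls any family of lines whose starting points are at least as spread out as a curve.

**Lemma 4.** *Let $\varsigma$ be a finite measure on $[0,1]$, and put $\bar S(s)=\int S_{we_1}(s)\,\varsigma(dw)$. Let $\xi$ be a measure on lines whose starting points lie in a ball of radius $C_0L$. Suppose that*
$$\xi(x_z\in B,\ |v_z|\in dw)\le r\,\varsigma(dw)$$
*for every ball $B$ of radius $r\ge1$. Then, with $L$ as the large parameter,*
$$\xi(\mathcal F_L)\prec\max_{1\le s\le L}s\,\bar S(s).$$

We first record some basic facts. Computing the volume of the collision cylinder gives, for $t>0$,
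$$\Lambda\{z:T(y,z)\in dt,\ v_z\in dv\}=\lambda\sigma|v-v_y|\,dt\,\nu(dv). \tag{2}$$
Negative contact times also have a bounded density. So there is $K\ge1$ with $\Lambda(N(y,J))\le K|J|$ for every interval $J$. In particular, $S_u$ is continuous and $S_u(t)\ge e^{-K(t+1)}$.

A *chain from $y$* is a sequence of distinct particles $z_1,\dots,z_n$ such that $T(y,z_1),T(z_1,z_2),\dots$ is monotone.

**Proposition 5.** *There is $R\ge1$ with the following property. For each line $y$ and $t\ge1$, outside an event of probability $e^{-t}$, every chain from $y$ with contact times at most $t$ has at most $Rt$ particles, all starting in $B(x_y,Rt)$.*

*Proof.* By the Mecke formula, the expected number of such chains with $n$ particles is at most $2(2Kt)^n/n!$. This is less than $e^{-t}$ for $n=\lceil Ct\rceil$ with $C$ large. The $i$th particle of a chain starts within distance $2t+i$ of $x_y$. ∎

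The fate of $y$ up to time $t$ is decided recursively by the particles reachable along decreasing chains. So the process is well defined. Let $\mathcal F_t^{\rm loc}$ be the set of lines $y$ that are free at time $t$ when only the particles starting in $B(x_y,Rt)$ are kept. Then
$$\mathbb P\big(y\in\mathcal F_t\,\triangle\,\mathcal F_t^{\rm loc}\big)\le e^{-t},\qquad t\geq 1. \tag{3}$$

A particle that is still present has not affected any other particle. Hence several lines added to $\omega$ are all present at time $t$ exactly when they all lie in $\mathcal F_t$ and have had no contact with each other. By the Mecke formula, the probability that an added line $y$ is annihilated by a particle belonging to a set $N$ is
$$\int_N\mathbb P\big(y,z\in\mathcal F_{T(y,z)}\big)\,\Lambda(dz). \tag{4}$$

For $0\le s<t$, let $D(s,t)$ be the density of movers annihilated by other movers during $(s,t]$. Every blockade destroyed after time $0$ removes one mover. By translation invariance,
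$$m(s)-m(t)=D(s,t)+b(s)-b(t). \tag{5}$$
In particular $b-m$ is nondecreasing, so
$$\lambda p\,\theta(p)\ge b(t)-m(t)\qquad\text{for all }t\geq 0. \tag{6}$$

Finally, fix $t\geq 1$ and $\tau\ge t/2$. Consider the moving lines that are within distance $3$ of a given point at time $\tau$ and have velocity within $\vartheta$ of a given vector. Let $\xi$ be the restriction of $dx\,\nu_1(dv)$ to these lines. For each ball $B$ of radius $r\ge1$,
$$\xi(x_z\in B,\ |v_z|\in dw)\le C\min(r/t,\vartheta)^{d-1}\,\varsigma_1(dw). \tag{7}$$
Indeed, for a given velocity the admissible starting points have bounded volume, and $x_z\in B$ confines the velocity to a ball of radius $Cr/t$. The uniform law on a sphere of radius at least $a$ gives mass at most $C\varrho^{d-1}$ to any ball of radius $\varrho$.

*Proof of Lemma 4.* Let $M$ be the maximum in the statement. Note that $\varsigma([0,1])\le e^{2K}\bar S(1)\le CM$. Fix an integer $n$, and put $s_i=L^{i/n}$ and $\rho=L^{1/n^2}$. For a cube $Q$ of side $s_i$, let
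$$Y_i(Q)=\xi\{z\in\mathcal F_{s_i}:x_z\in Q\}.$$
We show by induction on $i\le n$ that, for each such cube,
$$Y_i(Q)\le M_i:=C_i\,s_1\rho^iM$$
with overwhelming probability. For $i=1$ this holds deterministically.

Cover a cube $Q$ of side $s_{i+1}$ by grid cubes $Q'$ of side $s_i$. Define $Y^{\rm loc}(Q')$ like $Y_i(Q')$, using $\mathcal F^{\rm loc}_{s_i}$. By (3), the sum $\sum_{Q'}|Y_i(Q')-Y^{\rm loc}(Q')|$ has mean at most $CLMe^{-s_1}$. So it is at most $M$ with overwhelming probability. The induction hypothesis and a union bound now give, with overwhelming probability,
$$Y_{i+1}(Q)\le M+\sum_{Q'}X(Q'),\qquad X(Q')=\min\big(Y^{\rm loc}(Q'),2M_i\big).$$

The variables $X(Q')$ split into a bounded number of independent families. Their means sum to at most $Cs_{i+1}\bar S(s_i)+M\le Cs_1M$. Independent variables with values in $[0,A]$ satisfy the Chernoff bound
$$\mathbb P\Big(\sum X>2\sum\mathbb EX+\rho A\Big)\le e^{-\rho}.$$
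Thus $Y_{i+1}(Q)\le C(s_1M+\rho M_i)$ with overwhelming probability, which completes the induction.

A bounded number of cubes of side $L$ cover all starting points. Since $M_n=C_nL^{2/n}M$ and $n$ is arbitrary, the lemma follows. ∎

*Proof of Theorem 3.* Put $\bar S(t)=\int S_v(t)\,\nu_1(dv)$. Suppose that $\bar S(t)\le Ct^{-\gamma}$ for some $\gamma\in[0,1)$, as is true for $\gamma=0$. We will improve $\gamma$ to $\gamma+(1-\gamma)^2/5$. Iteration then brings $\gamma$ arbitrarily close to $1$.

For $\tau\in[3t/2,2t]$, let $g$ be the $dx\,\nu_1(dv)$-measure of the lines $z\in\mathcal F_{2t}$ with $|z(\tau)|<1/2$. Its mean is a constant multiple of $\bar S(2t)$. From $(\mathbb Eg)^2\le\mathbb Eg^2$ and translation invariance,
$$\bar S(2t)^2\le C\int\nu_1(dv)\int dx'\,\nu_1(dv')\,\mathbf 1\{|y(\tau)-z(\tau)|<1\}\,\mathbb P(y,z\in\mathcal F_{2t}), \tag{8}$$
where $y=(0,v)$ and $z=(x',v')$. Average over $\tau$, and split the integral according to whether $|v-v'|$ is less than $\vartheta=t^{-(1-\gamma)/2}$.

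If $|v-v'|\ge\vartheta$, the two lines overlap for a time at most $2/\vartheta$. For large $t$ this forces $T(y,z)\in(t,2t]$. By (4), these pairs contribute at most
$$\frac{C\bar S(t)}{\vartheta t}\le Ct^{-2\gamma-(1-\gamma)/2}.$$

For fixed $y$ and $\tau$, the remaining lines $z$ start in $B(0,3\vartheta t)$. By (7), Lemma 4 applies with $L=\vartheta t$ and $\varsigma=Ct^{-1}\varsigma_1$. The free lines among them therefore have measure $\prec t^{-1}(\vartheta t)^{1-\gamma}$. Their contribution to (8) is at most
$$\bar S(2t)\,t^{\epsilon}\vartheta^{1-\gamma}t^{-\gamma}\cdot C+Ce^{-t^c}\le Ct^{-2\gamma-(1-\gamma)^2/2+\epsilon}.$$
Taking $\epsilon=(1-\gamma)^2/10$ gives the claimed improvement.

The constants are uniform for $p\le3/5$. For larger $p$ the same proof applies with constants depending on $p$. ∎

## 3. Concentration of the collision rate

From now on $d\ge3$. Define
$$t_*=\inf\{t\ge0:b(t)\ge2m(t)\}.$$
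The removal of initial overlaps ignores velocities, so $b(0)/m(0)=p/(1-p)<2$ and $t_*>0$. All estimates below are for $t\le t_*$. In this range Theorem 3 gives
$$m(t)+b(t)\lesssim1/t. \tag{9}$$

Fix the following notation:
$$\delta=\tfrac1{30},\qquad h=t^{1-\delta},\qquad I=(t,t+h],\qquad c_0=\frac a{4R}.$$
Let $k=(0,u)$ be a test line. Let $\phi:[a,1]\to[0,1]$ be a measurable weight that vanishes on speeds less than $|u|$. Put
$$\mathcal A=\{z\in N_1(k,I):|v_z|\ge|u|,\ |v_z-u|\ge t^{-\delta}\},\qquad Z=\int_{\mathcal A\cap\mathcal F_{t-h}}\phi(|v_z|)\,\Lambda(dz).$$
Note that $0\le Z\le Kh$. This section proves the following.

**Lemma 6.** *Uniformly in $u$ and $\phi$, we have $|Z-\mathbb EZ|\prec t^{-1/5}$.*

We begin with upper bounds on the measure of the free lines that meet a given line.

**Proposition 7.** *Let $y$ be a line, and let $J\subset[t/2,2t]$ be an interval with $|J|\ge1$.*

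*(a) For $0<\vartheta\le3$,*
$$\Lambda\{z\in N_1(y,J)\cap\mathcal F_{c_0t}:|v_z-v_y|<\vartheta\}\prec\vartheta|J|/t.$$

*(b) If $|J|\le t$, then, with $|J|$ as the large parameter,*
$$\Lambda(N_0(y,J)\cap\mathcal F_{|J|})\prec\max_{1\le s\le|J|}s\,b(s).$$
*In particular, this measure is $\prec1$.*

*Proof.* Cover $J$ by at most $2|J|$ unit intervals. A line of $N_1(y,J)$ is within distance $3$ of $y$ at one of the corresponding grid times. Since $d\ge3$, we have $\min(r/t,\vartheta)^{d-1}\le C\vartheta r/t$. By (7), Lemma 4 applies with $L=c_0t$ and $\varsigma=C\vartheta|J|t^{-1}\varsigma_1$. Together with Theorem 3, this gives (a).

The lines of $N_0(y,J)$ start within distance $1$ of a segment of length at most $|J|$. So Lemma 4 applies with $L=|J|$ and $\varsigma=C\lambda p\,\delta_0$. This gives (b), and the last assertion follows from (9). ∎

Next we describe the effect of one extra particle.

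**Proposition 8.** *Add a line $z_0$ to a configuration, and put $T_0=-1$. There is a finite or infinite sequence of particles $z_1,z_2,\dots$ with increasing contact times $T_i=T(z_{i-1},z_i)$ and the following properties.*

- *For $i\ge1$, the particle $z_i$ is present in both systems just before $T_i$.*
- *From time $T_i$ until the next of these times, if there is one, the two systems differ exactly by $z_i$.*

*A line that is free at time $s$ in only one of the two systems has contact by time $s$ with some $z_i$ for which $T_i\le s$.*

*Proof.* Suppose that the two systems differ only by $z_i$. They evolve identically until $z_i$ collides with a particle $z_{i+1}$ in the system that contains $z_i$. Both are then removed from that system, while $z_{i+1}$ remains in the other. This proves the claim for finite configurations, and Proposition 5 allows us to pass to the limit.

For the last assertion, note that a line free in only one system must meet a particle that is present in only the other. ∎

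Call distinct particles $z_1,\dots,z_n$ an *active chain* if the times $T(z_{i-1},z_i)$, $2\le i\le n$, are increasing and at most $t$, and each $z_i$ is present just before $T(z_{i-1},z_i)$. The particles in Proposition 8 with $T_i\le t$ form an active chain. Let $H$ be the maximal length of an active chain whose first particle starts in $B(0,t^2)$.

**Proposition 9.** $H\prec1$.

*Proof.* Fix a small $\epsilon>0$. By Proposition 5 and the Mecke formula, the following holds with overwhelming probability. Every active chain counted by $H$ consists of particles starting in $B(0,2t^2)$, and at most $Rt^{4\epsilon}$ of its contact times precede $t^{4\epsilon}$.

Cover $(t^{4\epsilon},t]$ by dyadic intervals $(s,2s]$, and cut each of these into $\lceil t^{3\epsilon}\rceil$ equal windows. Fix one window $J\subset(s,2s]$. If $n$ contact times of an active chain fall in $J$, then there are $n$ distinct particles, all present at time $s$, such that consecutive ones have contact in $J$. The expected number of such tuples with first particle in $B(0,2t^2)$ is at most
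$$\mathbb E\int\mathbf 1\{|x_{z_1}|\le2t^2\}\prod_{i=1}^n\mathbf 1\{z_i\in\mathcal F_s\}\prod_{i=2}^n\mathbf 1\{z_i\in N(z_{i-1},J)\}\,d\Lambda^n. \tag{10}$$

Call a line $y$ *regular* if
$$\Lambda(N_1(y,J)\cap\mathcal F_s)\le t^{-2\epsilon}\quad\text{and}\quad\Lambda(N_0(y,J)\cap\mathcal F_s)\le t^{\epsilon}.$$
Apply Proposition 7 with $s$ in place of $t$. Since $|J|\ge t^\epsilon/2$, each fixed line is irregular with probability at most $e^{-t^c}$.

Two consecutive lines in (10) cannot both be stationary. Integrating successively over $z_n,\dots,z_2$, we see that tuples of regular lines contribute at most
$$Ct^{2d}\,2^n\,t^{-2\epsilon(n/2-1)}\,t^{\epsilon n/2}=Ct^{2d+2\epsilon}\big(2t^{-\epsilon/2}\big)^n.$$
The other tuples contribute at most $Cnt^{2d}(Kt)^ne^{-t^c}$. For $n=\lceil t^{\min(c/2,\epsilon)}\rceil$, both bounds are at most $e^{-t^{c'}}$ for some $c'>0$.

There are $O(t^{3\epsilon}\log t)$ windows. Hence $H\le Ct^{4\epsilon}\log t$ with overwhelming probability. ∎

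For a line $y$, let $\mathcal A_y$ be the set of lines in $\mathcal A$ that have contact with $y$ by time $t-h$.

**Proposition 10.** $\sup_y\Lambda(\mathcal A_y\cap\mathcal F_{t-h})\prec t^{1-d+3d\delta}$.

*Proof.* Only lines $y$ starting in $B(0,Ct)$ matter. Each of these stays within distance $1$, up to time $t$, of a line from a fixed set of polynomial size. It therefore suffices to fix $y$ and treat the set $\mathcal A'$ of lines in $\mathcal A$ that come within distance $2$ of $y$ at some time in $[0,t-h]$.

Fix a speed $w\ge\max(a,|u|)$, and let $z\in\mathcal A'$ have speed $w$. Write $v_z=u-\ell\,\mathbf e$ with $\ell>0$ and $|\mathbf e|=1$. Since $w\ge|u|$, the direction $\mathbf e$ determines $\ell$:
$$\ell=\ell(\mathbf e)=u\cdot\mathbf e+\sqrt{(u\cdot\mathbf e)^2+w^2-|u|^2}.$$
This function is bounded by $2$ and is $2$-Lipschitz on the unit sphere. With $T=T(k,z)$, we have
$$\big|z(\tau)-k(\tau)-(T-\tau)\ell\,\mathbf e\big|=1\qquad\text{for all }\tau. \tag{11}$$

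Let $W(\tau)=y(\tau)-k(\tau)$ and $\hat W=W/|W|$. Choose $\tau\le t-h$ at which $z$ is within distance $2$ of $y$. Then $|W(\tau)-(T-\tau)\ell\,\mathbf e|\le3$, while $(T-\tau)\ell\ge t^{1-2\delta}$. Hence $|\mathbf e-\hat W(\tau)|\le Ct^{2\delta-1}$. Using (11) at time $0$, we find that $x_z$ lies within $Ct^{2\delta}$ of the point
$$\Pi(\tau)=W(\tau)+\tau\,\ell(\hat W(\tau))\,\hat W(\tau).$$

The map $\Pi$ is semialgebraic in $\tau$ and in the parameters $u,w,y$. By the monotonicity theorem and uniform finiteness for semialgebraic families [vdD98, Chapter 3], its domain splits into at most $C(d)$ points and intervals, on each of which every coordinate of $\Pi$ is continuous and monotone. So the part of this curve inside any ball of radius $r'$ consists of at most $C(d)$ arcs, each of length at most $2dr'$. It follows that the possible starting points $x_z$ in a ball of radius $r\ge1$ have volume at most $Cr\,t^{2d\delta}$.

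Since $T\ell\ge t^{1-\delta}$, equation (11) at time $0$ also gives $|\mathbf e-x_z/|x_z||\le Ct^{\delta-1}$. Given $x_z$, the velocity $v_z$ is thus confined to a ball of radius $Ct^{\delta-1}$. This ball has mass at most $Ct^{(\delta-1)(d-1)}$ under the uniform law on the sphere of radius $w$. Therefore
$$\Lambda(z\in\mathcal A',\ x_z\in B,\ |v_z|\in dw)\le Cr\,t^{1-d+3d\delta}\,\varsigma_1(dw)$$
for every ball $B$ of radius $r\ge1$. Lemma 4 with $L=t/2$ and Theorem 3 complete the proof. ∎

*Proof of Lemma 6.* Fix $\epsilon>0$. Call a configuration *good* if $H\le t^\epsilon$ and the supremum in Proposition 10 is at most $t^{1-d+3d\delta+\epsilon}$. The probability that $\omega$ is not good is at most $e^{-t^c}$.

Suppose that two good configurations differ by one particle starting in $B(0,Ct)$. By Proposition 8, a line of $\mathcal A$ that is free in only one of them belongs to $\mathcal A_{z_i}$ for one of at most $t^\epsilon+1$ lines $z_i$. So the two values of $Z$ differ by at most
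$$\Delta=4\,t^{1-d+3d\delta+2\epsilon}.$$

Choose $n\le Ct^d$ unit grid cubes that cover $B(x_z,Rt)$ for all $z\in\mathcal A$. Let $\mathcal G_i$ be generated by the particles starting in the first $i$ cubes. By (3),
$$\mathbb E\big|Z-\mathbb E[Z\mid\mathcal G_n]\big|\le2Khe^{-(t-h)}.$$
It is therefore enough to control the martingale with increments $d_i=\mathbb E[Z\mid\mathcal G_i]-\mathbb E[Z\mid\mathcal G_{i-1}]$.

Let $Z^{(i)}$ be the value of $Z$ after deleting the particles that start in the $i$th cube. Its conditional expectations given $\mathcal G_i$ and $\mathcal G_{i-1}$ agree. Hence $\|d_i\|_q\le2\|Z-Z^{(i)}\|_q$ for $q\ge1$.

Put the deleted particles back one at a time, in random order. Their number $\mathcal N$ is Poisson with mean $\lambda$. Given $\mathcal N\ge j$, the configuration after $j$ insertions has the law of $\omega$ conditioned on $\mathcal N=j$. Since $\mathbb P(\mathcal N\ge j)\le e^\lambda\,\mathbb P(\mathcal N=j)$, the probability that any configuration in this sequence fails to be good is at most $e^{\lambda}e^{-t^c}$. For $q=t^{\min(c/2,\epsilon)}$ we obtain
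$$\|Z-Z^{(i)}\|_q\le\Delta\|\mathcal N\|_q+Kh\big(e^{\lambda}e^{-t^c}\big)^{1/q}\le Cq\Delta.$$

Burkholder's inequality [Bur88] states that $\|\sum d_i\|_q\le(q-1)\|(\sum d_i^2)^{1/2}\|_q$ for $q\ge2$. With Minkowski's inequality it gives
$$\Big\|\sum_id_i\Big\|_q\le Cq^2t^{d/2}\Delta\le Ct^{1-d/2+3d\delta+4\epsilon}\le Ct^{-1/5+4\epsilon}.$$
The last step uses $\delta=1/30$ and $d\ge3$. Markov's inequality with the $q$th moment finishes the proof. ∎

## 4. Rate equations and proofs of Theorems 1 and 2

Define
$$j(t)=\int|v|\,f_t(dv),\qquad\Phi(t)=\iint|u-v|\,f_t(du)f_t(dv),\qquad\beta(t)=\max_{1\le s\le2h}s\,b(s).$$
The next lemma is our rigorous version of (1).

**Lemma 11.** *For all large $t\le t_*$ the following hold.*

*(i) $m(t-h)-m(t+h)\lesssim t^{-\delta}m(t)$.*

*(ii) $-Ct^{-21/20}\le D(t,t+h)-\sigma h\,\Phi(t)\le Ct^{-1/20}m(t)$.*

*(iii) Suppose that $u=0$, or that $p=0$ and $|u|\le a$. Then $S_u(t-h)-S_u(t+h)\lesssim t^{-\delta}S_u(t)$, and for each $\epsilon>0$,*
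$$-Ct^{-1/20}-C_\epsilon t^{\epsilon-\delta}\beta(t)\ \le\ 1-\frac{S_u(t+h)}{S_u(t)}-\sigma h\int|v-u|\,f_t(dv)\ \le\ Ct^{-1/20}.$$

We deduce the two theorems first and prove the lemma afterwards.

Let $t_0$ be a large constant, and put
$$h_n=t_n^{1-\delta},\qquad t_{n+1}=t_n+h_n,\qquad r_n=t_n^{-1/20}.$$
Then $\sum_{i\ge n}r_i\le Ct_n^{-1/60}$. A subscript $n$ denotes evaluation at $t_n$, and $D_n=D(t_n,t_{n+1})$. We only use indices with $t_n\le t_*$. On $[0,t_0]$, both $m$ and $S_u$ lie between positive constants. Parts (i) and (iii) allow us to pass from the times $t_n$ to all other times.

We need one elementary inequality. For speeds $w,w'$, symmetry and the triangle inequality give
$$\mathbb E|wU-w'U'|=\tfrac12\,\mathbb E\big(|wU-w'U'|+|w'U-wU'|\big)\ge\kappa\,\frac{w+w'}2.$$
Since $f_t$ is rotation invariant, it follows that
$$\Phi\ge\kappa\,m\,j, \tag{12}$$
with equality in the unit-speed case.

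*Proof of Theorem 1.* If $p>3/5$, then (6) at time $0$ gives $\theta(p)\ge e^{-K}/3$, and both claims are immediate. So let $0<p\le3/5$.

*Step 1: the density of movers.* By (5), the upper bounds in Lemma 11, and $b_n\le2m_n$,
$$m_n-m_{n+1}\le Cm_n(h_nm_n+r_n).$$
Using (i), we get $1/m_{n+1}\le(1+Cr_n)/m_n+Ch_n$. Since $\sum r_n<\infty$, this yields $m_n\ge c/t_n$. Part (ii) can now be written as
$$D_n=\sigma h_n\Phi_n+O(r_nm_n). \tag{13}$$
By (12), $\Phi\ge\kappa am^2$. Therefore
$$\frac1{m_{n+1}}-\frac1{m_n}\ge \frac{D_n}{m_n^2}\ge h_n\big(\sigma\kappa a-Ct_n^{-1/60}\big).$$
We conclude that
$$m(t)\asymp1/t\qquad\text{for }1\le t\le t_*. \tag{14}$$

*Step 2: the lower bound.* The relative changes of $m$ and $S_0$ in one step are $\lesssim t_n^{-\delta}$, so their squares are $O(r_n)$. Thus (5), (13), and (iii) give
$$\log\frac{m_n}{m_{n+1}}=\sigma h_n\frac{\Phi_n}{m_n}+\frac{b_n-b_{n+1}}{m_n}+O(r_n), \tag{15}$$
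$$\log\frac{S_0(t_n)}{S_0(t_{n+1})}\le\sigma h_nj_n+O(r_n). \tag{16}$$
Put $\Psi(t)=S_0(t)\,m(t)^{-1/\kappa}$. By (12), (15), and (16), the function $\log\Psi$ decreases by at most $Cr_n$ in the $n$th step. Hence
$$\Psi(t)\ge c\,\Psi(s)\qquad\text{for }0\le s\le t\le t_*. \tag{17}$$

If $t_*$ were infinite, we would have $2m\ge b\ge cp\,m^{1/\kappa}$ at all times. Since $\kappa>1$, this contradicts $m\to0$. So $t_*<\infty$, and by continuity $2m(t_*)=b(t_*)=\lambda pS_0(t_*)$. Substituting into the definition of $\Psi$ gives
$$S_0(t_*)=\big(\tfrac12\lambda p\,\Psi(t_*)^\kappa\big)^{1/(\kappa-1)}.$$
By (6) and monotonicity of $S_0$,
$$\tfrac12S_0(t_*)\le\theta(p)\le S_0(t_*).$$
Since $\Psi(t_*)\ge c$ by (17), the lower bound follows.

*Step 3: the upper bound.* It remains to show that $\Psi(t_*)\le C$ in the unit-speed case. By (14) and (17),
$$b(s)\le Cb(t)\Big(\frac{m(s)}{m(t)}\Big)^{1/\kappa}\le\frac Ct\Big(\frac ts\Big)^{1/\kappa}\qquad\text{for }1\le s\le t\le t_*. \tag{18}$$
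Thus $\beta(t)\le Ct^{-\delta(1-1/\kappa)}$. For small $\epsilon$, the errors $t_n^{\epsilon-\delta}\beta(t_n)$ in (iii) are then summable. So (16) is an equality up to errors with a bounded sum.

The middle term in (15) is at most $C(h_nb_n+r_n)$. By (18) with $t=t_*$, these terms also have a bounded sum. Finally, (12) is an equality. Summing (15) and (16) now shows that $\log\Psi$ is bounded on $[0,t_*]$. ∎

*Proof of Theorem 2.* Here $t_*=\infty$, $\beta=0$, and $\Phi=\kappa m^2$. Step 1 above applies without change. By (13), (14), and (i),
$$\frac1{m_{n+1}}-\frac1{m_n}=\frac{D_n}{m_nm_{n+1}}=h_n\big(\sigma\kappa+O(t_n^{-1/60})\big).$$
Summing gives the formula for $m(t)$. Inserting that formula into (iii), we obtain
$$\log\frac{S_u(t_n)}{S_u(t_{n+1})}=\alpha(u)\log\frac{t_{n+1}}{t_n}+O(r_n).$$
Hence $t^{\alpha(u)}S_u(t)$ converges to a finite positive limit. ∎

The rest of this section proves Lemma 11. In order to condition on the survival of a test line, we need to know that this event is not too rare.

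**Proposition 12.** *For each $\epsilon>0$, all large $t\le t_*$, and all $|u|\le1$, we have $S_u(2t)\ge\exp(-t^\epsilon)$.*

*Proof.* Modify the dynamics by making $k=(0,u)$ an indestructible absorber: a particle that is present at its contact time with $k$ is removed. Let $X$ be the number of particles absorbed by time $2t$. Then $\{X=0\}=\{k\in\mathcal F_{2t}\}$.

An absorbed particle has affected no other particle, so deleting it lowers $X$ by exactly one. The Mecke formula gives
$$(i+1)\,\mathbb P(X=i+1)\le3Kt\,\mathbb P(X=i).$$
Summing over $i\le2\,\mathbb EX$ and using Markov's inequality, we get
$$\tfrac12\le\mathbb P(X\le2\,\mathbb EX)\le(1+3Kt)^{2\mathbb EX}\,\mathbb P(X=0).$$
It suffices to prove that $\mathbb EX\lesssim1$.

Let $z$ be a line with $T(k,z)\in(0,2t]$. Put $r=T(k,z)|v_z-u|$ and $s=r/(R+5)$. Then $|x_z|\ge r-1$ and $s\le\min(T(k,z),t)$. If $s\ge1$, no line starting in $B(x_z,Rs)$ has contact with $k$ by time $s$. By Proposition 5, an added particle $z$ is then absorbed with probability at most $S_{v_z}(s)+e^{-s}$. Changing variables from $T(k,z)$ to $r$ in (2) gives
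$$\mathbb EX\le C+C\int_1^t\big(m(s)+b(s)\big)\,ds\lesssim1,$$
where the last step is (9). ∎

We use Proposition 12 in the following form. If $0\le Y\le t^C$ and $Y\prec A$ with $A\ge t^{-C}$, then
$$\mathbb E[Y;\,k\in\mathcal F_s]\lesssim A\,S_u(s)\qquad\text{for all }s\le2t. \tag{19}$$
More generally, any error term $t^Ce^{-t^c}$ is negligible compared with $t^{-C}S_u(2t)$.

*Proof of Lemma 11.* Put $I'=(t-h,t+h]$. By (4), Proposition 7(a), and (19), the probability that $k$ is annihilated by a mover during $I'$ is $\lesssim t^{-\delta}S_u(t-h)$. This proves the first assertion of (iii), since in those cases only movers can annihilate $k$. Combined with (5) and $b(t-h)\le2m(t-h)$, it also proves (i).

For a weight $\phi$ as in Section 3, define
$$\mathcal R(u)=\int_{N_1(k,I)}\phi(|v_z|)\,\mathbb P\big(k,z\in\mathcal F_{T(k,z)}\big)\,\Lambda(dz),$$
$$\bar Z(u)=\sigma h\int\phi(|v|)\,|v-u|\,f_t(dv).$$
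By (2), (9), and (i), we have $\bar Z(u)\lesssim t^{-\delta}$ and $|\mathbb EZ-\bar Z(u)|\lesssim t^{-2\delta}$. Lemma 6 then gives
$$|Z-\bar Z(u)|\prec t^{-2\delta}. \tag{20}$$

*Upper bound on $\mathcal R$.* Let $Z'$ be the measure of the lines $z\in N_1(k,I)\cap\mathcal F_{t-h}$ with $|v_z-u|<t^{-\delta}$. By Proposition 7(a), $Z'\prec t^{-2\delta}$. Hence (19) and (20) give
$$\mathcal R(u)\le\mathbb E[Z+Z';\,k\in\mathcal F_t]\le S_u(t)\big(\bar Z(u)+Ct^{-1/20}\big). \tag{21}$$

*Lower bound on $\mathcal R$.* A line $z\in\mathcal F_{t-h}\setminus\mathcal F_{t+h}$ has contact during $I'$ with a particle $z'$ that is present at time $t-h$. Deleting $z'$ does not change the evolution of the other particles before that time. By the Mecke formula,
$$\mathcal R(u)\ge\mathbb E[Z;\,k\in\mathcal F_{t+h}]-\mathcal E(u),$$
where
$$\mathcal E(u)=\int_{N_1(k,I)}\Lambda(dz)\int_{N(z,I')}\Lambda(dz')\,\mathbb P(k,z,z'\in\mathcal F_{t-h}).$$
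By (19) and (20),
$$\mathcal R(u)\ge S_u(t+h)\big(\bar Z(u)-C_\epsilon t^{\epsilon-2\delta}\big)-\mathcal E(u). \tag{22}$$

Apply Proposition 7 to the integral over $z'$, and then Proposition 7(a) and (19) to the integral over $z$. Moving lines $z'$ contribute $\lesssim t^{-2\delta}S_u(t-h)$. Including the stationary ones, we get
$$\mathcal E(u)\lesssim t^{-\delta}\big(t^{-\delta}+\beta(t)\big)S_u(t-h). \tag{23}$$

When $|u|\ge a$, we bound the contribution of stationary $z'$ differently. Such a line starts within distance $Ch$ of both $k(t)$ and $z(t)$. For large $t$ it therefore starts more than $at/2=2Rc_0t$ away from both $x_k$ and $x_z$. By (3) and the independence of disjoint regions,
$$\mathbb P(k,z,z'\in\mathcal F_{c_0t})\le\mathbb P(k,z\in\mathcal F_{c_0t})\,S_0(c_0t)+Ce^{-c_0t}.$$
Integrating the factor $S_0(c_0t)$ over $z'$ gives at most $Ch\,b(c_0t)\lesssim t^{-\delta}$. Integrating the other factor over $z$ gives $\lesssim t^{-\delta}S_u(c_0t)$, by Proposition 7(a) and (19). Thus
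$$\mathcal E(u)\lesssim t^{-2\delta}S_u(c_0t)\qquad\text{for }|u|\ge a. \tag{24}$$

*Conclusion.* In the setting of (iii), take $\phi=1$. Then $\mathcal R(u)=S_u(t)-S_u(t+h)$ by (4). The remaining assertion of (iii) follows from (21), (22), and (23), since $2\delta>1/20$.

For (ii), let $\phi(w)$ equal $1$, $1/2$, or $0$ according as $w>|u|$, $w=|u|$, or $w<|u|$. This counts each colliding pair of movers once, from the point of view of its slower member. By translation invariance,
$$D(t,t+h)=2\lambda(1-p)\int\mathcal R(u)\,\nu_1(du),\qquad 2\int\bar Z(u)\,f_t(du)=\sigma h\,\Phi(t).$$
Integrating (21) gives the upper bound in (ii).

For the lower bound, integrate (22) and use (24). By (9), the error terms total $\lesssim t^{-1-2\delta}$. By (i) and $\bar Z\lesssim t^{-\delta}$, replacing $f_{t+h}$ with $f_t$ costs a further $\lesssim t^{-1-2\delta}$. Both errors are $O(t^{-21/20})$. ∎
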